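\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Birkhoff Conjecture from a count of periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaloshin, Koudjinan and Zhang proved that a nearly centrally symmetric table with rational caustics of rotation number $1/3$ and of all rational rotation numbers up to $1/4$ is an ellipse. Two recent preprints of OpenAI remove the symmetry for $C^\infty$ tables whose phase space is foliated by invariant curves near the boundary. We show that no invariant curve has to be assumed. A $C^{20}$ table is an ellipse if it has three periodic orbits of rotation number $1/q$ for each $q\ge q_0$, and sufficiently many polygons of maximal perimeter for finitely many rotation numbers. The number three is optimal, and the first condition alone forces the boundary to be analytic. We also show that the rational caustics of rotation numbers $1/q$, together with one arbitrarily sparse universal sequence of further ones, characterize ellipses. In both cases we construct the foliation and then apply the theorem of OpenAI.
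\end{abstract}

\section{Introduction}

By a \emph{table} we mean a bounded convex domain $\Omega\subset\R^2$ whose support function $h$ satisfies $h+h''>0$. We call the table $C^m$ if $h\in C^m$. A particle moves along chords of $\Omega$ and is reflected elastically at $\partial\Omega$. The billiard map $T$ sends one collision, recorded by its position and its angle in $(0,\pi)$, to the next.

Parametrize $\partial\Omega$ counterclockwise by $\gamma:\T=\R/\Z\to\R^2$, and let $\rho=p/q\in(0,1/2)$ be in lowest terms. A \emph{$\rho$--polygon} is a sequence $(x_j)_{j\in\Z}$ with
\[
x_j\le x_{j+1}\le x_j+1,\qquad x_{j+q}=x_j+p .
\]
Its perimeter is $\sum_{j=0}^{q-1}|\gamma(x_{j+1})-\gamma(x_j)|$. When counting, we identify sequences that differ by a shift of the index or by an integer. The periodic orbits of rotation number $\rho$ are the critical points of the perimeter at which the inequalities are strict. By Birkhoff's theorem \cite{Bir} there are at least two of them.

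\begin{definition}
A $\rho$--polygon is \emph{maximal} if it has the largest perimeter among all $\rho$--polygons. We write $n_\rho(\Omega)\in\{1,2,\dots,\infty\}$ for the number of maximal $\rho$--polygons. We call $\rho$ \emph{integrable} if every boundary point is a vertex of one of them.
\end{definition}

Equivalently, $\rho$ is integrable when $T$ has an invariant graph made of periodic points of rotation number $\rho$; see \cite{MF}. This is the case when $\Omega$ has a rational caustic of rotation number $\rho$. In an ellipse every rational $\rho\in(0,1/2)$ is integrable, and the Birkhoff Conjecture asks for a converse. Its strong version, stated in \cite{KKZ}, assumes only the caustics of rotation numbers $1/q$, $q\ge q_0$.

Bialy \cite{Bia} showed that only the disc has its whole phase cylinder foliated by essential invariant curves. Converses for tables close to ellipses were obtained in \cite{ADK,KS,HKS,Kov,Hua}. Bialy and Mironov \cite{BM} proved that a centrally symmetric table is an ellipse if the region between the boundary and a curve of $4$--periodic orbits is foliated by invariant curves. Kaloshin, Koudjinan and Zhang \cite{KKZ} extended this to $C^{40}$ tables that are nearly centrally symmetric and have a rational caustic of rotation number $1/3$. In September 2026, OpenAI \cite{O1,O2} proved that a $C^\infty$ table is an ellipse as soon as some neighbourhood of the boundary is foliated by invariant curves.

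Each of these global results needs a full circle of periodic orbits for every small rational rotation number. Our main result replaces these circles by finitely many orbits: \emph{for each large $q$ one needs only three orbits of rotation number $1/q$, and no other rotation number with denominator $q$.}

\subsection{Main results (a technical formulation)}

\begin{theorem}\label{main}
For every $M>1$ and every integer $q_0\ge3$ there is $K=K(M,q_0)$ with the following property. Let $\Omega$ be a table with $\|h\|_{C^{20}}\le M$ and $h+h''\ge1/M$. Assume that:
\begin{itemize}
\item[(a)] for every $q\ge q_0$ there are at least three periodic orbits of rotation number $1/q$;
\item[(b)] $n_{p/q}(\Omega)\ge K$ whenever $0<p/q\le1/q_0$ and $q\le K$.
\end{itemize}
Then $\Omega$ is an ellipse.
\end{theorem}

\begin{corollary}\label{cor}
There is a function $\nu:\mathbb N\to\mathbb N$ such that every $C^{20}$ table with $n_{p/q}\ge\nu(q)$ for all sufficiently small $p/q$ is an ellipse. In particular, a $C^{20}$ table with infinitely many maximal $\rho$--polygons for every small rational $\rho$ is an ellipse.
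\end{corollary}

In the next statement the rotation numbers do not depend on any bound for the table.

\begin{theorem}\label{sparse}
For any sequence of integers $N_k\ge3$ there are rationals $\rho_k\in(0,1/N_k)$ with the following property. If a $C^{20}$ table has infinitely many periodic orbits of rotation number $1/q$ for all large $q$, and $n_{\rho_k}=\infty$ for all large $k$, then it is an ellipse.
\end{theorem}

Both theorems rest on a regularity result.

\begin{theorem}\label{analytic}
A $C^{20}$ table with at least three periodic orbits of rotation number $1/q$ for all large $q$ has real-analytic boundary.
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Under the hypotheses of \cite[Theorem 1]{KKZ}, or of \cite{O1,O2}, all small rationals are integrable. So Corollary~\ref{cor} contains these results. The absence of a symmetry assumption is inherited from \cite{O1,O2}. What is new is the passage from a count of orbits to a foliation.

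\item[(ii)] In Theorem~\ref{main}, three cannot be replaced by two, and for large $q_0$ condition (b) cannot be dropped. See Appendix~\ref{app:sharp}.

\item[(iii)] A foliation involves of the order of $n^2$ rotation numbers with denominator at most $n$. Theorem~\ref{sparse} involves at most $n+f(n)$, where $f$ tends to infinity as slowly as we wish. It falls short of the strong Birkhoff Conjecture, because we cannot remove the $\rho_k$. Neither $K$ nor the $\rho_k$ are effective.

\item[(iv)] The preprints \cite{O1,O2} are used only through Proposition~\ref{collar}. Theorem~\ref{analytic} does not depend on them. Neither does the fact that (a) and (b) make every rational $\rho\le1/q_0$ integrable (Proposition~\ref{allrho}).
\end{itemize}
\end{remark}

Several ideas come from earlier work. Testing the $q$-th Fourier mode in Lazutkin's coordinate \cite{Laz} against the action of $q$--gons goes back to Avila, De Simoi and Kaloshin \cite{ADK}. Huang and Kaloshin \cite{HK} proved a finite-dimensionality result for integrable deformations. In \cite[\S2]{O2}, analyticity of a $C^\infty$ table is derived from the integrability of the rotation numbers $1/q$. We borrow from there the use of an unconstrained function $u$ as the unknown. Lemma~\ref{three} is a quantitative form of the Sturm--Hurwitz theorem. Counting zeros by means of an ideal is Bautin's method; see \cite{FY}.

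In \S\ref{sec:aux} we introduce the reduced action and state two auxiliary lemmas, which are proved in Appendices~\ref{app:W} and~\ref{app:max}. In \S\ref{sec:main} we prove Theorems~\ref{analytic} and~\ref{main}, and in \S\ref{sec:sparse} Theorem~\ref{sparse}. Appendix~\ref{app:sharp} contains the examples.

\section{The reduced action and some auxiliary facts}\label{sec:aux}

\subsection{The Lazutkin parametrization}

Let $\kappa$ be the curvature. Rescale the table so that $\int\kappa^{2/3}ds=1$, and use the parameter $x\in\T$ with $dx=\kappa^{2/3}ds$. Put $u=\frac13\log\kappa$. Up to a rigid motion,
\[
\gamma(x)=\int_0^xe^{-2u+i\psi},\qquad \psi(x)=\int_0^xe^{u}.
\]
Conversely, a real function $u$ on $\T$ defines a table exactly when the three \emph{closing functions}
\[
\int_0^1e^u-2\pi,\qquad \int_0^1e^{-2u\pm i\psi}
\]
vanish. We then call $u$ itself a table. If $h\in C^{20}$, then $u\in C^{18}$. Under the bounds of Theorem~\ref{main}, $\|u\|_{C^{18}}$ is bounded in terms of $M$.

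Write $e_k(x)=e^{2\pi ikx}$, $u=\sum\hat u(k)e_k$ and $\langle k\rangle=\max(1,|k|)$. Let $\|u\|_{7,\eta}$ be the $C^7$ norm of a periodic holomorphic function on the strip $|\im x|<\eta$. For an integer $N\ge2$ and $L\in[0,\infty]$, set
\[
\mu(k)=e^{\min(|k|,L)/N},\qquad
\|u\|_{N,L}=\sup_k\,\langle k\rangle^{18}\mu(k)|\hat u(k)| .
\]
We abbreviate $\|u\|_{N,\infty}$ to $\|u\|_N$, and denote by $X_N$ the complex Banach space with this norm. Its elements are holomorphic for $|\im x|<1/(2\pi N)$.

\subsection{The reduced action}

The periodic orbits of rotation number $1/q$ are the critical points of a function of one variable. Put $\lambda_k=q^2/k^2$ if $k\in q\Z\setminus\{0\}$, and $\lambda_k=0$ otherwise.

\begin{lemma}\label{W}
For every $B$ there is $C$ such that, for all $q\ge C$, there is a function $W_q(\theta;u)$, of period $1/q$ in $\theta$, with the following properties.
\begin{itemize}
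\item[(i)] It is defined and real for real $\theta$ and real $u$ with $\|u\|_{C^7}<B$. There it is $C^4$ in $(\theta,u)$, and its derivatives of order at most four are bounded by $Cq^{-2}$.
\item[(ii)] If such a $u$ is a table, its periodic orbits of rotation number $1/q$ are in bijection with the critical points of $W_q(\cdot\,;u)$ modulo $1/q$.
\item[(iii)] For any $\eta>Cq^{-2}$, it extends holomorphically to $\|u\|_{7,\eta}<B$, $|\im\theta|<\eta-Cq^{-2}$. On this set $|W_q|\le Cq^{-2}$, and
\begin{equation}\label{lin}
\big|e_{-k}(\theta)\,d_uW_q(\theta;u)e_k-\lambda_k\big|\le C\,\frac{q+|k|}{q^2}
\qquad(|k|\le q^2).
\end{equation}
\end{itemize}
\end{lemma}

\subsection{Maximal polygons of analytic tables}

For a table $u$, let $\ell_\rho(x;u)$ be the largest perimeter of a $\rho$--polygon with $x_0=x$. This function is continuous in $(x,u)$. It is constant in $x$ exactly when $\rho$ is integrable. Distinct maximal $\rho$--polygons have no common vertex \cite{MF}, so $\ell_\rho(\cdot\,;u)$ has at least $n_\rho(u)$ maximum points.

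Call a subset of a connected real-analytic manifold \emph{thin} if it is covered by countably many connected analytic submanifolds of smaller dimension. The zero set of a nonzero analytic function $g$ is thin. Indeed, in local coordinates it is covered by the sets $\{\partial^\alpha g=0,\ d\partial^\alpha g\neq0\}$.

\begin{lemma}\label{max}
Let $\rho\in(0,1/2)$ be rational.
\begin{itemize}
\item[(i)] Suppose $\rho$ is integrable for a table $u_*\in X_N$. Then $\ell_\rho$ is the restriction of a bounded holomorphic function on the product of a strip around $\T$ and a ball around $u_*$ in $X_N$.
\item[(ii)] If tables $u_i$ converge to $u_*$ in $X_N$ and $n_\rho(u_i)\to\infty$, then $\rho$ is integrable for $u_*$. This includes the case $u_i=u_*$, $n_\rho(u_*)=\infty$.
\item[(iii)] Let $Y\subset X_N$ be a connected finite-dimensional real-analytic manifold consisting of tables. The set of $u\in Y$ for which $\rho$ is integrable is either $Y$ or thin.
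\end{itemize}
\end{lemma}

\section{Proof of Theorem~\ref{main}}\label{sec:main}

\subsection{The reduced action is almost linear}

For a function $f$ of period $1/q$, put
\[
[f]=\frac{\sup_\R|f'|}{2\pi q}+\frac{\sup_\R|f''|}{(2\pi q)^2}.
\]
Then $|\hat f(\pm q)|\le[f]$ and $[e_{lq}]\le2l^2$. If $f$ is holomorphic for $|\im\theta|<\eta$ and $\eta q\ge1/(4\pi)$, summing its Fourier series gives
\begin{equation}\label{strip}
[f]\le Ce^{-2\pi\eta q}\sup_{|\im\theta|<\eta}|f|.
\end{equation}

\begin{proposition}\label{key}
For every $A\ge1$ there is $C$ with the following property. Let $q\ge N\ge C$, $L\in[0,\infty]$ and $\|u\|_{N,L}\le6A$. Assume that $u$ is real or that $L=\infty$. Then
\[
\Big[W_q(\cdot\,;u)-\sum_{l\ne0}\frac{\hat u(lq)}{l^2}e_{lq}\Big]
\le\frac{Cq^{-1/10}}{q^{18}\mu(q)} .
\]
\end{proposition}

\begin{proof}
All constants depend only on $A$. Put $J=q^{9/10}$ and write $u=u_0+v_1+v_2$. Here $u_0$ contains the modes $|k|\le J$, $v_1$ the modes $J<|k|\le L$, and $v_2$ the remaining ones. Split $v_i=v_i^\flat+v_i^\sharp$, where $v_i^\sharp$ contains the modes $|k|>q^2$. Define $\sigma$ by
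\[
2\pi\sigma=\min(1,L/J)/N .
\]
Considering the cases $L\le J$ and $L>J$ separately, one finds
\begin{equation}\label{weights}
\begin{gathered}
e^{2\pi\sigma|k|}\le\mu(k)\quad(|k|\le J),\qquad \mu(q)\le e^{2\pi\sigma q},\\
\mu(q)\le\mu(k)\,e^{2\pi\sigma|lq-k|}\quad(|k|>J,\ l\ne0).
\end{gathered}
\end{equation}
The first inequality gives $\|u_0\|_{7,\sigma+1/J}\le C$. Since $J^{-10}=q^{-9}$, we also have
\begin{equation}\label{tails}
\begin{aligned}
\|v_1\|_{7,\sigma}&\le Cq^{-9},&\|v_1^\sharp\|_{7,\sigma}&\le Cq^{-20},\\
\|v_2\|_{C^7}&\le Cq^{-9}/\mu(q),\quad&\|v_2^\sharp\|_{C^7}&\le Cq^{-20}/\mu(q).
\end{aligned}
\end{equation}
Fix $B=B(A)$ in Lemma~\ref{W} larger than the sum of these bounds plus one. Write $W(u)=W_q(\cdot\,;u)$ and
\[
W(u)=W(u_0)+dW(u_0)(v_1^\flat+v_2^\flat)+Q_1+Q_2,
\]
where
\begin{align*}
Q_1&=W(u_0+v_1)-W(u_0)-dW(u_0)v_1^\flat,\\
Q_2&=W(u)-W(u_0+v_1)-dW(u_0)v_2^\flat .
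\end{align*}
All four terms have period $1/q$.

\emph{The first term} is holomorphic and bounded in the strip of half-width $\eta=\sigma+1/(2J)$. By \eqref{strip} and \eqref{weights},
\[
[W(u_0)]\le C\exp(-\pi q^{1/10})/\mu(q).
\]

\emph{The term $Q_1$} vanishes unless $L>J$, and then $\sigma q\ge1/(2\pi)$. By Lemma~\ref{W}(iii) and Cauchy's estimates in $u$,
\[
|Q_1|\le Cq^{-2}\big(\|v_1\|_{7,\sigma}^2+\|v_1^\sharp\|_{7,\sigma}\big)\le Cq^{-20}
\quad\text{for }|\im\theta|<\sigma-Cq^{-2}.
\]
Hence $[Q_1]\le Cq^{-20}/\mu(q)$.

\emph{The term $Q_2$} vanishes if $L=\infty$. Otherwise $u$ is real, and Lemma~\ref{W}(i) and \eqref{tails} give
\[
\|Q_2\|_{C^2}\le Cq^{-2}\Big(\big(\|v_1\|_{C^7}+\|v_2\|_{C^7}\big)\|v_2\|_{C^7}+\|v_2^\sharp\|_{C^7}\Big)
\le\frac{Cq^{-20}}{\mu(q)} .
\]

\emph{The linear term.} Let $J<|k|\le q^2$. By \eqref{lin}, the Fourier coefficient of index $lq$ of $dW(u_0)e_k-\lambda_ke_k$ is at most $C(q+|k|)q^{-2}e^{-2\pi\eta|lq-k|}$. Using \eqref{weights}, the linear term therefore differs from $\sum_{|k|\le q^2}\lambda_k\hat u(k)e_k$, in the seminorm $[\,\cdot\,]$, by at most
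\begin{equation}\label{double}
\frac{C}{q^2\mu(q)}\sum_{l\ne0}l^2\sum_{|k|>J}\frac{q+|k|}{|k|^{18}}\,e^{-\pi|lq-k|/J}.
\end{equation}
We claim that
\[
(q+|k|)\,|k|^{-18}e^{-\pi|lq-k|/(2J)}\le C|lq|^{-17}.
\]
This is clear if $|k|\ge|lq|/2$. Otherwise the exponential is at most $\exp(-\frac\pi4|lq|^{1/10})$, which also suffices. The other half of the exponential in \eqref{double} has sum $O(J)$ over $k$. So \eqref{double} is at most $CJq^{-19}/\mu(q)$, which is the asserted bound.

Finally, $\sum_{|k|>q^2}\lambda_k\hat u(k)e_k$ has seminorm at most $Cq^{-20}/\mu(q)$.
\end{proof}

\subsection{Three periodic orbits imply analyticity}

\begin{lemma}\label{three}
Let $f=2\re(ae_q)+r$, where $r$ is a real $C^2$ function of period $1/q$. If $f$ has at least three critical points modulo $1/q$, then $|a|\le[r]$.
\end{lemma}

\begin{proof}
Use the variable $2\pi q\theta$. Two of the critical points have the form $m\pm\alpha$ with $0<\alpha\le\pi/3$. The derivative $g$ of $2\re(ae_q)$ equals $-r'$ at these points, and it satisfies
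\begin{align*}
g(m+\alpha)+g(m-\alpha)&=2g(m)\cos\alpha,\\
g(m+\alpha)-g(m-\alpha)&=2g'(m)\sin\alpha .
\end{align*}
Hence $|g(m)|\le2\sup|r'|$ and $|g'(m)|\le2\sup|r''|$. Since $g^2+g'^2=4|a|^2$, the lemma follows.
\end{proof}

The next proposition contains Theorem~\ref{analytic}.

\begin{proposition}\label{uniform}
For every $A\ge1$ there is $N_*(A)$ with the following property. Let $u$ be a table satisfying (a), with $\sup_k\langle k\rangle^{18}|\hat u(k)|\le A$. Then $\|u\|_N\le3A$ for every $N\ge\max(q_0,N_*(A))$.
\end{proposition}

\begin{proof}
We show by induction on the integer $L$ that $\|u\|_{N,L}\le3A$. This holds for $L=0$. If it holds for $L-1$, then $\|u\|_{N,L}\le3Ae^{1/N}\le6A$, so Proposition~\ref{key} applies. Together with Lemmas~\ref{W}(ii) and~\ref{three}, it gives for $q\ge N$
\[
|\hat u(q)|\le4\sum_{l\ge2}|\hat u(lq)|+\frac{Cq^{-1/10}}{q^{18}\mu(q)} .
\]
Since $\mu(lq)\ge\mu(q)$,
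\[
q^{18}\mu(q)|\hat u(\pm q)|\le24A\sum_{l\ge2}l^{-18}+CN^{-1/10}\le3A
\]
when $N_*(A)$ is large. For $|k|<N$ we have $\mu(k)\le e<3$, so the same bound holds there. This closes the induction. Now let $L\to\infty$.
\end{proof}

\subsection{Coordinates on the space of analytic tables}

For $u\in X_N$ with $\|u\|_N<6A$, define
\[
\xi(u)=\sum_{|k|<N}\hat u(k)e_k,\qquad
c(u)=\sum_{|k|\ge N}\widehat{W_{|k|}(\cdot\,;u)}(k)\,e_k .
\]

\begin{lemma}\label{chart}
After increasing $N_*(A)$, the following holds for $N\ge N_*(A)$.
\begin{itemize}
\item[(i)] The map $u\mapsto\xi(u)+c(u)$ is a biholomorphism from the ball $\|u\|_N<4A$ onto an open subset of $X_N$. Both it and its inverse preserve real functions.
\item[(ii)] The functions $\partial_\theta W_q(\theta;u)$, $q\ge N$, are holomorphic and bounded uniformly in $q$ for $\|u\|_N<4A$ and $|\im\theta|<3/(8\pi N)$.
\end{itemize}
\end{lemma}

\begin{proof}
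Put $R(u)=\xi(u)+c(u)-u$. By Proposition~\ref{key} with $L=\infty$, its $k$-th mode has norm at most $C|k|^{-1/10}$ in $X_N$. So $R$ is a uniform limit of holomorphic maps on the ball of radius $6A$, and $\|R\|_N\le CN^{-1/10}$. For large $N$, Cauchy's estimate gives $\|dR\|\le1/2$ on the ball of radius $4A$. Moreover $R$ commutes with complex conjugation. This proves (i). Part (ii) follows from Lemma~\ref{W}(iii) with $\eta=1/(2\pi N)$.
\end{proof}

We use $(\xi,c)$ as coordinates. In particular,
\[
\mathcal M_{A,N}=\{u\text{ real}:\ \|u\|_N<4A,\ c(u)=0\}
\]
is a real-analytic manifold, diffeomorphic to an open subset of $\R^{2N-1}$. Suppose a table in this ball has infinitely many periodic orbits of rotation number $1/q$ for each $q\ge N$. Then each analytic function $W_q(\cdot\,;u)$ is constant, so the table lies in $\mathcal M_{A,N}$.

\subsection{Many maximal polygons imply rational integrability}

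We need two classical facts.

\smallskip\noindent
\emph{Cartan's division with bounds} \cite[Chapter II, \S D]{GR}. Let $g_1,\dots,g_r$ be holomorphic germs at $\xi_*\in\mathbb C^n$, and let $V$ be a neighbourhood of $\xi_*$. There are a neighbourhood $V'$ and a constant $C$ with the following property. Every bounded holomorphic $F$ on $V$ whose germ lies in the ideal $(g_1,\dots,g_r)$ satisfies $|F|\le C\sup_V|F|\sum_j|g_j|$ on $V'$.

\smallskip\noindent
\emph{\L ojasiewicz's stratification} \cite[\S2]{BiM}. A real-analytic subset of an open set in $\R^n$ has a locally finite partition into connected analytic submanifolds.

\begin{proposition}\label{allrho}
There is $K=K(M,q_0)$ such that, under the hypotheses of Theorem~\ref{main}, every rational $\rho\in(0,1/q_0]$ is integrable.
\end{proposition}

\begin{proof}
Suppose not. Then for each $i$ there is a table $u_i$ that satisfies the hypotheses with $K=i$ and has a non-integrable rational in $(0,1/q_0]$.

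By Proposition~\ref{uniform}, $\|u_i\|_{N'}\le3A$ for some $A$ and some $N'\ge\max(q_0,N_*(A))$, both independent of $i$. Put $N=2N'$. Along a subsequence, $u_i$ converges in $X_N$ to a table $u_*$. By Lemma~\ref{max}(ii), every rational $\rho\le1/q_0$ is integrable for $u_*$. Hence $u_*$ has coordinates $(\xi_*,0)$. Let $(\xi_i,c_i)$ be the coordinates of $u_i$.

\medskip\noindent
\emph{Step 1: an ideal.} Consider the following holomorphic functions of $u$ near $u_*$:
\begin{itemize}
\item the three closing functions;
\item $\partial_x\ell_\rho(x;u)$, for rational $\rho\le1/q_0$ and $x$ in a strip $S_\rho$ slightly narrower than that of Lemma~\ref{max}(i);
\item $\partial_\theta W_q(\theta;u)$, for $q\ge N$ and $|\im\theta|<3/(8\pi N)$.
\end{itemize}
Their restrictions to $c=0$ generate an ideal $\cI$ in the ring of holomorphic germs at $\xi_*\in\mathbb C^{2N-1}$. This ring is Noetherian. So $\cI$ is generated by the restrictions of finitely many functions $g_1,\dots,g_r$ from the list. Put
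\[
\Delta(u)=\|c(u)\|_N+\sum_{j=1}^r|g_j(u)|,\qquad \Delta_i=\Delta(u_i).
\]

Let $F$ be holomorphic and bounded on a ball $V$ around $u_*$, with $F|_{c=0}\in\cI$. By Cauchy's estimate, $F(\xi,c)-F(\xi,0)=O(\|c\|_N\sup_V|F|)$ near $u_*$, and likewise for the $g_j$. Cartan's theorem then gives
\begin{equation}\label{div}
|F(u)|\le C_V\,\Delta(u)\sup_V|F|
\end{equation}
on a neighbourhood of $u_*$ that depends only on $V$.

\medskip\noindent
\emph{Step 2: $\Delta_i=0$ for large $i$.} Otherwise pass to a subsequence with $\Delta_i>0$.

Fix $\rho$. By \eqref{div}, the functions $\partial_x\ell_\rho(\cdot\,;u_i)/\Delta_i$ are uniformly bounded on $S_\rho$ for large $i$. By (b), the number of their zeros on $\T$ tends to infinity. By the theorems of Montel and Hurwitz, they tend to zero locally uniformly. For each fixed $q\ge N$, Lemma~\ref{W}(ii) allows the same argument for $\partial_\theta W_q(\cdot\,;u_i)/\Delta_i$. The closing functions vanish at $u_i$. Therefore
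\begin{equation}\label{small}
g_j(u_i)=o(\Delta_i)\ \text{ for each }j,\qquad
\hat c_i(k)=o(\Delta_i)\ \text{ for each fixed }k .
\end{equation}

It remains to control the high modes of $c_i$, and here we use (a). By Lemma~\ref{chart}(ii), the estimate \eqref{div} applies to $\partial_\theta W_q$ uniformly in $q\ge N$ and $\theta$. Hence
\[
\big|\widehat{W_q(\cdot\,;u_i)}(lq)\big|\le C\Delta_i\,e^{-3|l|q/(4N)}\qquad(l\ne0),
\]
with $C$ independent of $i$, $q$ and $l$. Lemma~\ref{three} bounds the first harmonic by the higher ones:
\[
|\hat c_i(\pm q)|\le C\Delta_i\sum_{l\ge2}l^2e^{-3lq/(4N)}\le C\Delta_i\,e^{-3q/(2N)} .
\]
Thus $q^{18}e^{q/N}|\hat c_i(\pm q)|/\Delta_i\to0$ as $q\to\infty$, uniformly in $i$. With \eqref{small}, this gives $\|c_i\|_N=o(\Delta_i)$. So $\Delta_i=o(\Delta_i)$, which is absurd.

\medskip\noindent
\emph{Step 3: all rotation numbers at once.} Let $Z$ be the set of real $u$ in a small ball around $u_*$ with $\Delta(u)=0$. It is an analytic subset of an open part of $\mathcal M_{A,N}$. If the ball is small enough, \eqref{div} shows that $Z$ consists of tables.

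By Step 2 and local finiteness, some stratum $Y$ of $Z$ contains $u_i$ for infinitely many $i$. In particular $u_*\in\overline Y$. Fix a rational $\rho\le1/q_0$. By \eqref{div}, $\rho$ is integrable at all points of $Z$ close enough to $u_*$. These points include a nonempty open subset of $Y$, which is not thin. By Lemma~\ref{max}(iii), $\rho$ is integrable on all of $Y$.

The stratum $Y$ does not depend on $\rho$. So for each $u_i\in Y$ every rational $\rho\le1/q_0$ is integrable, a contradiction.
\end{proof}

\subsection{Completion of the proof using \cite{O1}}

We quote two results.

\begin{theorem}[{\cite[Appendix D]{KKZ}}]\label{kkz}
Let $\rho_1<\rho_2$ be rational, and suppose that all rationals in $[\rho_1,\rho_2]$ are integrable. Then the region between the invariant graphs of rotation numbers $\rho_1$ and $\rho_2$ is foliated by continuous invariant graphs.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{O1}, based on \cite{O2}}]\label{openai}
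Let $\Omega$ be a $C^\infty$ table. Let $U$ be a $T$--invariant open annulus containing all collisions with angle in $(0,\eta)$, for some $\eta>0$. Suppose there is a homeomorphism $\T\times(0,1)\to U$ taking each circle $\T\times\{b\}$ to an essential $T$--invariant curve. Then $\Omega$ is an ellipse.
\end{theorem}

\begin{proposition}\label{collar}
An analytic table for which all sufficiently small rationals are integrable is an ellipse.
\end{proposition}

\begin{proof}
Apply Theorem~\ref{kkz} to the intervals $[1/(q+1),1/q]$ for all large $q$. The graphs of rotation number $1/q$ converge uniformly to the boundary of the cylinder, because their steps are at most $2/q$ (Appendix~\ref{app:W}). The resulting foliation satisfies the hypothesis of Theorem~\ref{openai}.
\end{proof}

Theorem~\ref{main} now follows from Theorem~\ref{analytic} and Propositions~\ref{allrho} and~\ref{collar}. \qed

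\medskip
For Corollary~\ref{cor}, let $\nu(q)$ be the largest of $3$ and the numbers $K(j,j)$, $3\le j\le q$. A fraction $p/q\le1/j$ has $q\ge j$. So a table as in the corollary satisfies the hypotheses of Theorem~\ref{main} with $M=q_0=j$, for $j$ large. \qed

\section{Proof of Theorem~\ref{sparse}}\label{sec:sparse}

We construct the $\rho_k$ together with connected analytic manifolds $Y_k$, $k\ge1$, some of which may be empty. For $k\ge0$ let $I_k$ be the set of odd multiples of $2^k$. These sets partition the positive integers, and $\min I_k>k$.

Let $(Y_j)_{j\in I_0}$ list the components of all the manifolds $\mathcal M_{A,N}$, with integers $A\ge1$ and $N\ge N_*(A)$. Each component is listed infinitely often. At step $k=1,2,\dots$ the manifold $Y_k$ is already defined. We choose $\rho_k$ and $(Y_j)_{j\in I_k}$ according to three cases.

\begin{enumerate}
\item $Y_k$ is empty or consists of ellipses. Take any rational $\rho_k\in(0,1/N_k)$, and let the $Y_j$ be empty.
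\item Some closing function is not identically zero on $Y_k$. Then the tables in $Y_k$ form a thin set. Cover it by connected submanifolds $Y_j$ of smaller dimension, and take any rational $\rho_k\in(0,1/N_k)$.
\item $Y_k$ consists of tables, not all of them ellipses. By Proposition~\ref{collar}, some rational $\rho_k\in(0,1/N_k)$ fails to be integrable at some point of $Y_k$. By Lemma~\ref{max}(iii), the set where $\rho_k$ is integrable is thin. Cover it by connected submanifolds $Y_j$ of smaller dimension.
\end{enumerate}

Now let $u$ be a table as in the theorem. By Proposition~\ref{uniform} and the observation after Lemma~\ref{chart}, it lies in some $\mathcal M_{A,N}$. By Lemma~\ref{max}(ii), there is $k_0$ such that $\rho_k$ is integrable for $u$ whenever $k\ge k_0$.

There are indices $k\ge k_0$ with $u\in Y_k$. Choose one for which $\dim Y_k$ is least. In cases 2 and 3, $u$ would lie in some $Y_j$ of smaller dimension with $j>k$. So case 1 holds, and $u$ is an ellipse. \qed

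\appendix

\section{Proof of Lemma~\ref{W}}\label{app:W}

All constants in this appendix depend only on $B$.

\medskip\noindent
\emph{The generating function.} For a continuous complex function $U$ on $[-\frac12,\frac12]$ and $t\in\mathbb C$, put
\[
a=\int e^{-2U},\qquad
b=\iint e^{-2U(\tau)-2U(\tau')}\,\frac{1-\cos\big(t\int_\tau^{\tau'}e^U\big)}{t^2}\,d\tau\,d\tau',
\]
\[
\cG(U,t)=\frac{b}{a\big(1+\sqrt{1-t^2b/a^2}\big)} .
\]
The function $\cG$ is even in $t$. It is holomorphic and bounded when $t$ is small and $U$ is close to a constant of modulus at most $B$.

Let $u$ be a table and $U(\tau)=u(z+t\tau)$. The arc between $\gamma(z-t/2)$ and $\gamma(z+t/2)$ has length $ta$, and its chord has length $t\sqrt{a^2-t^2b}$. Their difference is
\[
D(z,t)=t^3\,\cG\big(u(z+t\,\cdot),t\big).
\]
We take this as the definition of $D$ for arbitrary $u$ and small $t$.

At $t=0$ we have $\cG=b/(2a)$. This is unchanged when a constant is added to $U$, and it equals $1/24$ at constants. Its differential at a constant is $V\mapsto\int\beta V$, where
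\[
\beta(\tau)=\tfrac14\Big(-4\big(\tau^2+\tfrac1{12}\big)+2\big(\tfrac14-\tau^2\big)+\tfrac13\Big)=\frac{1-12\tau^2}{8}.
\]
The three terms come from the factors $e^{-2U}$ in $b$, from the inner integral, and from $1/a$. We have
\begin{equation}\label{kernel}
\int\beta=\int\tau\beta=0,\qquad
\int\beta(\tau)e^{2\pi il(\tau+1/2)}d\tau=-\frac3{4\pi^2l^2}\quad(l\in\Z\setminus\{0\}).
\end{equation}
In particular, $\cG(u(z+t\,\cdot),t)$ has no linear term in $t$. Taylor's formula with integral remainder gives
\[
D=\frac{t^3}{24}+P,\qquad P=t^5H(z,t;u).
\]
Here $H$ is $C^5$ in $(z,t,u)$, with bounded derivatives, for $\|u\|_{C^7}<B$. In the complex case $H$ is holomorphic and obeys the same bounds, as long as the segment $z+t[-\frac12,\frac12]$ lies in the strip.

\medskip\noindent
\emph{The reduction.} Put $\omega=1/q$. Write a configuration as $x_j=\theta+j\omega+w_j$, where $w$ is $q$--periodic with mean zero. Set
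\[
z_j=\tfrac12(x_j+x_{j+1}),\qquad t_j=x_{j+1}-x_j=\omega+\omega^3y_j .
\]
The sequence $y$ has mean zero and determines $w$ linearly, with $|w|\le\omega^2|y|$ in the supremum norm. The action is
\begin{equation}\label{action}
\cA=\sum_{j=0}^{q-1}D(z_j,t_j)
=\frac{\omega^2}{24}+\sum_{j=0}^{q-1}\Big(\frac{\omega^7y_j^2}8+\frac{\omega^9y_j^3}{24}+P(z_j,t_j)\Big).
\end{equation}
Its partial derivatives are $\partial\cA/\partial x_j=m_{j-1}-m_j+f_j$, where
\[
m_j=\frac{t_j^2}8+P_t(z_j,t_j),\qquad
f_j=\frac{P_z(z_{j-1},t_{j-1})+P_z(z_j,t_j)}2 .
\]
Let $\Pi$ subtract the mean of a sequence. Let $S$ be the inverse of the backward difference on sequences of mean zero, so that $\|S\|\le q$. For fixed $\theta$, the action is critical in $y$ exactly when
\begin{equation}\label{crit}
\Pi m=S\Pi f .
\end{equation}
Equivalently,
\[
y=\Phi(y,\theta,u):=-\tfrac12\omega^2\Pi(y^2)-4\omega^{-4}\Pi P_t+4\omega^{-4}S\Pi f .
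\]

We have $P_t=t^4(5H+tH_t)$ and $P_z=t^5H_z$. Also, a change $\delta y$ moves $z_j$ and $t_j/\omega$ by at most $\omega^2|\delta y|$. Hence, for any sufficiently large fixed $R_0$ and all large $q$, the map $\Phi$ sends the ball $|y|\le R_0$ into its interior, with Lipschitz constant $O(\omega^2)$. Its derivatives in $(y,\theta,u)$ of order at most four are bounded uniformly in $q$. The same is therefore true of the unique fixed point $y(\theta,u)$. We evaluate $\cA$ there and define
\[
W_q(\theta;u)=-\frac{4\pi^2}3\,q^2\Big(\cA-\frac{\omega^2}{24}\Big).
\]
Shifting the index replaces $\theta$ by $\theta+\omega$. By uniqueness, $W_q$ has period $1/q$. Part (i) now follows from \eqref{action}.

\medskip\noindent
\emph{Part (ii).} The total arc length is fixed, so the critical points of $\cA$ are periodic orbits. At the fixed point, $\partial\cA/\partial x_j$ does not depend on $j$. It therefore vanishes exactly when $\partial_\theta W_q=0$.

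It remains to see that every periodic orbit has $|y|\le R_0$, if $R_0$ was chosen large enough. Small steps are comparable to the angles of reflection, so $t_{j+1}\le Ct_j$ when $t_j$ is small. The equation $\partial\cA/\partial x_{j+1}=0$ then gives $t_{j+1}=t_j(1+O(t_j^2))$. Some step is at most $\omega$, so for large $q$ all steps are at most $2\omega$. Now \eqref{crit} shows that the numbers $t_j^2$ differ from each other by $O(\omega^4)$. Since the $t_j$ have mean $\omega$, we get $t_j=\omega+O(\omega^3)$.

\medskip\noindent
\emph{Part (iii).} The same contraction works for complex $y$. Indeed, $u$ is evaluated only at points whose imaginary part is within $Cq^{-2}$ of $\im\theta$. This gives the extension and its bound. Since $\cA$ is critical in $y$,
\[
d_uW_q\,v=-\frac{4\pi^2}3\,q^2\sum_jt_j^3\;d_U\cG\big(u(z_j+t_j\,\cdot),t_j\big)\,v(z_j+t_j\,\cdot).
\]
Each functional $d_U\cG$ here is within $O(\omega)$ of integration against $\beta$. Moreover $t_j^3=\omega^3(1+O(\omega^2))$, and for $|k|\le q^2$,
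\[
e_k(z_j+t_j\tau)=e_k(\theta)\,e_k\big((j+\tfrac12+\tau)\omega\big)\big(1+O(|k|\omega^2)\big).
\]
Summing over $j$ and using \eqref{kernel} gives \eqref{lin}. \qed

\section{Proof of Lemma~\ref{max}}\label{app:max}

We use two standard facts of Aubry--Mather theory \cite{MF}. A maximal $\rho$--polygon is a periodic orbit, and it is determined by $x_0$. Let $E(u)\subset\T$ be the compact set of vertices of maximal $\rho$--polygons.

At a maximal polygon, the Hessian $Q$ of the perimeter is negative semidefinite. It is a cyclic tridiagonal matrix whose entries for neighbouring vertices are positive. Suppose $Q(\zeta)=0$ and $\zeta_0=0$. Then $Q(|\zeta|)\ge Q(\zeta)=0$, so the vector $|\zeta|$ lies in the kernel of $Q$. Row $0$ gives $\zeta_{\pm1}=0$, and the following rows give $\zeta=0$. Thus the Hessian with $x_0$ fixed is nondegenerate.

The squared length of a chord is
\[
\int_x^{x'}e^{-2u+i\psi}\cdot\int_x^{x'}e^{-2u-i\psi}.
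\]
It is holomorphic in $(x,x',u)$. It is unchanged when $1$ is added to both $x$ and $x'$, whether or not $u$ is a table.

Let $x_*\in E(u_*)$. By the implicit function theorem, the critical point with $x_0$ fixed continues holomorphically to all $(x,u)$ near $(x_*,u_*)$. For real $x$ and tables $u$, compactness and uniqueness show that every polygon realizing $\ell_\rho(x;u)$ is close to the one at $(x_*,u_*)$. It therefore lies on this branch. So $\ell_\rho$ extends holomorphically near $(x_*,u_*)$.

\medskip\noindent
(i) If $E(u_*)=\T$, the local branches agree on overlaps, and finitely many of them cover $\T$.

\medskip\noindent
(ii) The sets $E(u_i)$ accumulate only on $E(u_*)$. Cover $E(u_*)$ by finitely many discs centred on it, such that $\ell_\rho$ extends to a neighbourhood of each closed disc. In one of them, the number of zeros of $\partial_x\ell_\rho(\cdot\,;u_i)$ is unbounded. By Hurwitz's theorem, $\ell_\rho(\cdot\,;u_*)$ is constant there. So $E(u_*)$ has nonempty interior. This interior is also closed, because $\ell_\rho(\cdot\,;u_*)$ is analytic near each point of $E(u_*)$. Hence $E(u_*)=\T$.

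\medskip\noindent
(iii) The set $Z_\rho\subset Y$ where $\rho$ is integrable is closed, since $\ell_\rho$ is continuous. By (i), each of its points has a connected neighbourhood in which $Z_\rho$ is the common zero set of the analytic functions $\partial_x\ell_\rho(x;\cdot)$, $x\in\T$. So $Z_\rho$ either fills that neighbourhood or is thin in it. Consequently the interior of $Z_\rho$ is closed. If this interior is nonempty, then $Z_\rho=Y$. Otherwise a countable cover by such neighbourhoods shows that $Z_\rho$ is thin. \qed

\section{Both conditions of Theorem~\ref{main} are needed}\label{app:sharp}

With two orbits in place of three, condition (a) always holds, and (b) alone does not suffice. To see this, fix $K$ and choose in the unit disc $K$ regular polygons for each of the finitely many rotation numbers in (b). Make a small smooth inward dent along an arc that avoids their vertices. The maximal polygons of the new table are close to regular ones. Pushing their vertices radially onto the circle therefore does not decrease their perimeter. Hence the chosen polygons are still maximal, and the new table is not an ellipse.

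Condition (a) alone does not suffice for large $q_0$. The disc $u\equiv\log2\pi$ lies in some $\mathcal M_{A,N}$ with $N\ge4$. At the disc, the differentials of the three closing functions are independent and involve only $\hat u(0)$ and $\hat u(\pm1)$. So the tables in $\mathcal M_{A,N}$ near the disc form a manifold of dimension $2N-4$. The ellipses depend on only two parameters, the eccentricity and the origin of $x$, so this manifold contains other tables. For each of them and each $q\ge N$, the function $W_q$ has no first harmonic. By the Sturm--Hurwitz theorem it has at least four critical points modulo $1/q$, which gives four periodic orbits.

\end{document}
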